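\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Corners, spirals and the critical dimension]
{Time-optimal problem with control in a ball.\\ Corners, spirals and the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all pairs $(n,k)$, $2\le k<n$, for which the time-optimal trajectories of a generic $n$-dimensional control-affine system with control in the $k$-dimensional ball are piecewise $C^1$. If $4n<(k+1)(k+2)$, every time-optimal trajectory, however long, is $C^1$ apart from at most two corners. Otherwise an open set of systems has optimal controls that make infinitely many turns in finite time; this happens already for $n=3$, $k=2$. In every dimension, a normal time-optimal trajectory of a generic system has at most $4(n-1)/(k(k-1))$ nondegenerate switchings in total.
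\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are concerned with the regularity of time-optimal trajectories of the system
\begin{equation}\label{sys}
\dot q=f_0(q)+\sum_{i=1}^k u_if_i(q),\qquad q\in M,\quad u\in U.
\end{equation}
Here $M$ is a smooth manifold of dimension $n$, $U$ is the closed unit ball of $\R^k$, the vector fields are smooth, and $f_1,\dots,f_k$ are linearly independent.

For $k<n$ no regularity holds without further assumptions, since every measurable control is optimal for some system \cite{Su86}. The classical question is therefore whether the optimal trajectories of a \emph{generic} system consist of finitely many regular pieces; see Problem~I of \cite{Ag}, where it is posed for $k=1$. In that case the answer is positive for $n=2$ \cite{Su82}, and local bounds for $n=3$, away from a small set, are given in \cite{Sch,ASi}. In high dimension there are extremals with accumulating switchings which survive perturbations \cite{Ku,ZB}.

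For $n=3$, $k=2$, Agrachev and Biolo \cite{AB1} studied the switchings outside a discrete set of ``bad points'', and suggested that the complexity of optimal controls is governed mainly by $n-k$. In \cite{AB2} they described the least degenerate switchings for all $n$ and $k$. We call these switchings \emph{ordinary}. Their optimality is studied in \cite{AB3}, and the nearby flow in \cite{CFOR}. Orieux and Roussarie \cite{OR} showed that extremals can reach the singular locus also in the limit case of \cite{AB1}. In arbitrary dimension, Boarotto, Chitour and Sigalotti \cite{BCS}, following \cite{BS}, proved that for even $k$ the extremals of a generic system are smooth outside a countable set with a bounded order of accumulation. Optimal controls turning along logarithmic spirals are known near singular extremals of the second order \cite{CM,ZB,MR}, but generic systems have no such extremals \cite{CJT}.

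In this paper we decide for which $n>k\ge2$ generic time-optimal trajectories are piecewise $C^1$. This is so if and only if
$$4n<(k+1)(k+2).$$
In this range a time-optimal trajectory has at most two corners, and at most one if $k\ge5$. Outside it, an open set of systems has time-optimal controls that turn infinitely many times around the ball (Theorem~\ref{main}). Thus the relevant quantity is $n/k^2$. For $k=n-1$ the expected regularity holds when $n\ge4$, but it fails stably at the bad points of \cite{AB1}.

We also prove a bound which is valid in all dimensions and is not local. For a generic system, the \emph{total} number of ordinary switchings on a normal time-optimal trajectory is at most $4(n-1)/(k(k-1))$, whatever its endpoints and duration (Theorem~\ref{count}). The reason is that each such switching imposes $k(k-1)/2$ conditions on an extremal. The difficulty is that between two switchings the extremal may cross arbitrarily degenerate points, where no flow is defined. We do not analyse these points. Instead, we use optimality to show that the passage through them is a rectifiable relation, whose dimension in the normal case is at most that of the graph of a flow.

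\section{Preliminaries}

\subsection{Time-optimal problem and generic systems}
Throughout, $2\le k<n$. Let $\F$ be the space of tuples $f=(f_0,\dots,f_k)$ with $f_1,\dots,f_k$ everywhere independent. We assume that it is not empty and give it the Whitney $C^\infty$ topology. A property is \emph{generic} if it holds on a countable intersection of open dense sets. We also use the \emph{weak} topology, that of uniform convergence of all derivatives on compact sets; it is metrizable and separable. For $v\in\R^k$ we write $f_v=\sum_{i=1}^k v_if_i$.

A trajectory of \eqref{sys} is \emph{time-optimal} if no trajectory joins its endpoints in less time. It is then injective, and its subarcs are time-optimal. A trajectory determines its control up to a null set, and limits of controls are understood as essential limits. The trajectory is piecewise $C^1$ exactly when the control has one-sided limits everywhere and these differ at finitely many times, the \emph{corners}.

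We use Thom's transversality theorem \cite{GG} in the following standard form. Let $W$ be a bundle over $M$, and let $\Psi(j^rf,w)\in\R^m$ be a smooth function of $w\in W$ and of the $r$-jet of $f$ at the base point of $w$, defined on an open set. Suppose that $\Psi$ is a submersion in the jet variable, and let $Z\subset\R^m$ be a submanifold. Then for generic $f$ the map $w\mapsto\Psi(j^rf,w)$ is transversal to $Z$.

\subsection{First and second order necessary conditions}
\begin{notation}
For $\lambda\in T^*M$ and $a,b,c\in\{0,\dots,k\}$ put
$$h_a=\la\lambda,f_a\ra,\qquad h_{ab}=\la\lambda,[f_a,f_b]\ra,\qquad h_{abc}=\la\lambda,[f_a,[f_b,f_c]]\ra.$$
The indices $i,j,l$ of the controlled fields run from $1$ to $k$. Let $P=(h_1,\dots,h_k)$ and $E=(h_{01},\dots,h_{0k})$. Let $B$ be the skew-symmetric matrix defined by $\la Bv,w\ra=\la\lambda,[f_v,f_w]\ra$. The \emph{singular locus} is $\Lambda=\{\lambda\ne0: P=0\}$.
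\end{notation}

Along a solution of the adjoint system we have
\begin{equation}\label{adj}
\dot\lambda=\vec h_0+\sum_{i=1}^k u_i\vec h_i,\qquad \dot P=E+Bu.
\end{equation}
A nonzero solution is an \emph{extremal} if $\la P,u\ra=|P|$ almost everywhere. The function $H=h_0+|P|$ is constant along an extremal, which is called \emph{normal} if $H\neq0$. Outside $\Lambda$ we have $u=P/|P|$, and extremals are trajectories of the smooth field $\vec H$.

Given a control $u$, let $\mathcal V$ be the space of $v\in L^\infty([0,T],\R^k)$ such that $|\la u,v\ra|\le C\sqrt{1-|u|^2}$ for some $C$. It contains all bounded $v$ orthogonal to $u$, and all bounded $v$ supported in a set where $|u|\le c<1$.

\begin{proposition}\label{index}
A time-optimal trajectory is the projection of an extremal for which the form
$$Q(v)=\int_0^T|P|\,|v|^2dt-\iint_{s<t}\la K(s,t)v(s),v(t)\ra\,ds\,dt$$
has finite negative index on $\mathcal V$. Here $K$ is a continuous matrix function with $K(t,t)=B(\lambda(t))$.
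\end{proposition}

We call it an \emph{extremal of finite index}.

\begin{proof}
Put $\tilde u=(u,\sqrt{1-|u|^2})$. To a bounded function $\tilde v=(v,v_0)$ orthogonal to $\tilde u$ we associate the admissible control $(u+v)/\sqrt{1+|\tilde v|^2}$. Let $F(\tilde v,\theta)=(q_1,\theta)$, where $q_1$ is the point reached at time $T$ with this control when the right-hand side of \eqref{sys} is multiplied by $1+\theta$. By optimality, $F$ is not locally open at $0$.

By \cite[Theorem 20.3]{AS}, there is then a nonzero covector annihilating the image of $D_0F$ for which the Hessian of $F$ has positive index less than the corank. Its $M$-component $\lambda(T)$ is nonzero, and we extend it to a solution of \eqref{adj}. Now take $\theta=0$. The first order condition reads $(P,0)=\mu\tilde u$ for a function $\mu(t)$. The Hessian is the restriction to $\ker D_0F$ of
$$-\int\mu|\tilde v|^2dt+\iint_{s<t}\big\la\lambda(0),[g^s_{v(s)},g^t_{v(t)}]\big\ra\,ds\,dt,\qquad g^t_v=(\Phi_t^{-1})_*f_v,$$
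where $\Phi_t$ is the flow of the control $u$; see \cite[Chapter 20]{AS}. The kernel has finite codimension, so this form has finite positive index on the whole space.

On variations supported in a set of small measure the first term dominates, so $\mu\ge0$. Hence $\mu=|P|$ and $\lambda$ is an extremal. It remains to restrict the form to those $\tilde v$ with $v_0=0$ wherever $|u|=1$.
\end{proof}

\subsection{Ordinary switchings}
\begin{definition}
A point of $\Lambda$ is \emph{ordinary} if $E\notin BU$. An \emph{ordinary switching} of an extremal is an interior time at which it passes through an ordinary point.
\end{definition}

\begin{theorem}[{\cite[Theorem 3.4]{AB2}}]\label{AB}
If $E\notin BU$, there are a unique $d>0$ and unique unit vectors $u_\pm$ such that $E+Bu_\pm=\pm d\,u_\pm$. An ordinary switching $\bar t$ is an isolated zero of $P$, and $u(\bar t\pm0)=u_\pm$.
\end{theorem}

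Conversely,
\begin{equation}\label{conv}
E+Bw=d\,w,\quad |w|=1,\quad d>0\qquad\Longrightarrow\qquad E\notin BU.
\end{equation}
Indeed, $d\,w=B(w+w')$ with $|w'|\le1$ would give $\la w,w+w'\ra=0$, so that $w'=-w$ and $d=0$. The map $(d,w,B)\mapsto(d\,w-Bw,B)$ is an immersion, because $\la(d-B)\delta w,\delta w\ra=d|\delta w|^2$. It is therefore a diffeomorphism of $(0,\infty)\times S^{k-1}\times\mathfrak{so}(k)$ onto the open set $\{E\notin BU\}$. Consequently
$$\mathcal S=\{(E,B):E\notin BU,\ \la Bv,v'\ra=0\text{ for all }v,v'\perp u_+\}$$
is a closed submanifold of that open set, of codimension $(k-1)(k-2)/2$.

\section{Statement of the result}

\begin{theorem}\label{main}
Let $2\le k<n$.
\begin{enumerate}
\item If $4n<(k+1)(k+2)$, then for a generic system every time-optimal trajectory is piecewise $C^1$. It has at most two corners, and at most one if $k\ge5$.
\item If $4n\ge(k+1)(k+2)$, there is a non-empty open subset of $\F$ in which every system has a time-optimal trajectory that is not piecewise $C^1$. This trajectory is the only optimal one between its endpoints. Its control has infinite variation and has no one-sided limits at an interior time.
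\end{enumerate}
\end{theorem}

The theorem follows from three statements. The first needs no genericity and includes the limit case $E\in B\,\partial U$.

\begin{proposition}\label{limits}
Let an extremal of finite index meet $\Lambda$ at a time $t_*$, at a point where $(E,B)\neq0$. Then the control has one-sided limits $u_\pm$ at $t_*$. They are unit vectors, and the form $\la B\cdot,\cdot\ra$ vanishes on each of the hyperplanes $u_\pm^\perp$. If $u_+\ne u_-$, then $t_*$ is an ordinary switching.
\end{proposition}

The second holds in all dimensions.

\begin{theorem}\label{count}
Put $\kappa=k(k-1)/2$. For a generic system the following holds. If an extremal over a time-optimal trajectory has at least $N\ge1$ ordinary switchings, then
$$N(\kappa-1)\le 2n-3.$$
If the extremal is normal, then $N\kappa\le2n-2$.
\end{theorem}

For the third, let $J$ be the $k\times k$ matrix with $Je_1=e_2$, $Je_2=-e_1$ and $Je_i=0$ for $i>2$. Put $S=I+2J^TJ+J$. If the first coordinate plane is identified with $\mathbb C$, then $S$ is multiplication by $3+\mathrm i$ on this plane and the identity on its orthogonal complement.

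\begin{theorem}\label{spiral}
There is $\eps>0$, depending only on $k$, with the following property. Suppose that at $\bar\lambda\in T^*M$ we have $h_0=1$, $P=E=0$, $B=0$ and
\begin{equation}\label{third}
|h_{00j}|\le\eps,\qquad |h_{lij}|\le\eps,\qquad |h_{i0j}-S_{ji}|\le\eps\qquad\text{for all }i,j,l.
\end{equation}
Then for small $T>0$ there is an extremal $\lambda(t)$, $|t|\le T$, with $\lambda(0)=\bar\lambda$, whose projection is the only time-optimal trajectory between its endpoints. Its control is smooth for $t\ne0$ and satisfies
$$|u_1+\mathrm iu_2|\ge\tfrac12,\qquad \tfrac12\le t\,\frac d{dt}\arg(u_1+\mathrm iu_2)\le2.$$
\end{theorem}

\begin{remark}
For $n=3$, $k=2$, such a spiral passes near the origin for every system that is $C^2$-close to
$$f_0=\big(1-\tfrac32(x_1^2+x_2^2)\big)\partial_{x_0},\qquad f_1=\partial_{x_1}-x_0x_2\partial_{x_0},\qquad f_2=\partial_{x_2}+x_0x_1\partial_{x_0}.$$
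On the other hand, in these dimensions Proposition~\ref{limits} and Theorem~\ref{count} show that a normal optimal control of a generic system has at most four discontinuities outside the bad points of \cite{AB1}. These points form a discrete set, and each is visited at most once.
\end{remark}

\begin{remark}
Theorem~\ref{count} does not count discontinuities at covectors with $E=0$, $B=0$, which can be present generically when $4n\ge(k+1)(k+2)$. For $k=2$ it gives no bound on extremals that are not normal. We do not claim that its bounds are attained.
\end{remark}

\section{Proof}
We prove Proposition~\ref{limits}, Theorem~\ref{count} and Theorem~\ref{spiral} in this order, and then deduce Theorem~\ref{main}.

\subsection{Proof of Proposition \ref{limits}}
Here $E$ and $B$ denote the values at $t_*$. If $B=0$, then $E\ne0$ and $P(t)=(t-t_*)(E+o(1))$, and all the assertions follow. So let $B\ne0$. We work to the right of $t_*$; the left side is symmetric. The argument is a version of the one behind the Goh condition \cite{Go,AS}, applied at a single instant.

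For $w\in U$ put
$$A_\delta(w)=\{t\in(t_*,t_*+\delta):|u(t)-w|<\delta\}.$$
Let $\mathcal C$ be the set of those $w$ for which every $A_\delta(w)$ has positive measure. We must show that $\mathcal C$ is a single point.

Consider sequences $v_m\in\mathcal V$ supported in compact subintervals of $(t_*,T]$ that shrink to $t_*$. We call $Y\in\R^k$ \emph{accessible} if $\int v_m\to Y$ for such a sequence with $\|v_m\|_{L^1}$ and $\int|P||v_m|^2$ bounded. We call $Y$ \emph{free} if, moreover, $\int|P||v_m|^2\to0$ and $\|v_m-\rho_mY\|_{L^1}\to0$ for some probability densities $\rho_m$. Multiples of free vectors are free.

\smallskip\noindent\emph{Step 1. If $Y$ is accessible and $Z$ is free, then $\la BY,Z\ra=0$.}
Let $v_m$ and $z_m$ be the corresponding sequences. Since $K(s,t)\to B$ as $s,t\to t_*$, the numbers $Q(v_m)$ are bounded and $Q(z_m)\to0$. Pass to subsequences so that the support of $v_m$ precedes that of $z_m$, and the functions $w_m=v_m+z_m$ are supported in disjoint intervals. Then
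$$Q(w_m)=Q(v_m)-\la BY,Z\ra+o(1).$$
If $\la BY,Z\ra\ne0$, we can replace $Z$ by a multiple so that $Q(w_m)\le-1$ for large $m$. For $m\ne m'$, both tending to infinity, the mixed term $Q(w_m,w_{m'})$ tends to zero, because $\la B(Y+Z),Y+Z\ra=0$. Thus $Q$ is negative definite on subspaces of arbitrarily large dimension, a contradiction.

\smallskip\noindent\emph{Step 2. Free vectors.}
If some $w\in\mathcal C$ had $|w|<1$, then $P$ would vanish almost everywhere on $A_\delta(w)$ for small $\delta$. Every vector would be free, and Step~1 would give $B=0$. So $\mathcal C$ consists of unit vectors.

Call $w$ \emph{heavy} if $\int_{A_\delta(w)}dt/|P|=\infty$ for all $\delta$. Since $P$ is Lipschitz and $P(t_*)=0$, the integral of $1/|P|$ diverges at $t_*$. By compactness of $U$ there is a heavy vector $\bar u$, and it belongs to $\mathcal C$.

If $w$ is heavy, every $Z\perp w$ is free. Indeed, let $\rho$ be the probability density proportional to $(|P|+\eta)^{-1}$ on $A=A_\delta(w)\cap[t_*+\eta,T]$. Then
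$$\int|P|\rho^2\le\Big(\int_A\frac{dt}{|P|+\eta}\Big)^{-1}\longrightarrow0\qquad\text{as }\eta\to0.$$
We take $v=\rho\,(Z-\la Z,u\ra u/|u|^2)$, with $\delta\to0$ and $\eta$ small in terms of $\delta$.

\smallskip\noindent\emph{Step 3. If $w\in\mathcal C$, $Y\perp w$ and $Z\perp\bar u$, then $\la BY,Z\ra=0$.}
If $w$ is heavy, this follows from Steps 1 and 2. Otherwise there are times $t_m\downarrow t_*$ with $P(t_m)\ne0$ and $u(t_m)\to w$. Let $L$ be a Lipschitz constant of $P$, and fix $0<\eta<1/2$. On the interval $I_m=[t_m,t_m+\eta|P(t_m)|/L]$ we have $|u-u(t_m)|\le2\eta$. The functions
$$v_m=|I_m|^{-1}\mathbf 1_{I_m}\,(Y-\la Y,u\ra u)$$
satisfy $\int|P||v_m|^2\le2L|Y|^2/\eta$. A subsequence gives an accessible vector within distance $2\eta|Y|$ of $Y$. Now apply Step~1 and let $\eta\to0$.

\smallskip\noindent\emph{Step 4. The limit.}
Taking $w=\bar u$, we see that the form vanishes on $\bar u^\perp$. As $B\neq0$, it follows that $Z=B\bar u$ is nonzero and
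\begin{equation}\label{image}
BZ=-|Z|^2\bar u.
\end{equation}
With this $Z$, Step~3 gives $w^\perp\subset\bar u^\perp$ for all $w\in\mathcal C$. Hence $\mathcal C\subset\{\bar u,-\bar u\}$.

If $P$ has no zeros in a right neighbourhood of $t_*$, then $u$ is continuous there, and $\mathcal C$ is one point. Otherwise the zeros accumulate at $t_*$. Let $w\in\mathcal C$. Arbitrarily near $t_*$, the control is then close to $w$ either on a subset of $\{P=0\}$ of positive measure, or on a whole interval between two consecutive zeros. On both kinds of sets $\dot P$ has mean zero, so \eqref{adj} gives $E+Bw=0$. Since $B\bar u\neq0$, this cannot hold for both $w=\bar u$ and $w=-\bar u$. Hence $\mathcal C=\{\bar u\}$.

\smallskip\noindent\emph{Step 5. Jumps.}
The one-sided derivatives of $P$ at $t_*$ are $E+Bu_\pm$. Since $P=|P|u$, they equal $\pm d_\pm u_\pm$ with $d_\pm\ge0$. Suppose that $E\in BU$. Then \eqref{conv}, applied to $(E,B)$ and to $(-E,-B)$, gives $d_\pm=0$. So $u_+-u_-\in\ker B$. By \eqref{image}, $u_+$ lies in the image of $B$, which is orthogonal to $\ker B$. Thus $\la u_+,u_+-u_-\ra=0$, that is, $u_+=u_-$. \qed

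\subsection{Proof of Theorem \ref{count}}
Put $D=2n-2$. Multiplying the extremal by a positive constant, we may assume that $H=\nu\in\{-1,0,1\}$. We call a set \emph{$m$-rectifiable} if it is covered by countably many Lipschitz images of subsets of $\R^m$. These dimensions add under products, and an $m$-rectifiable subset of $\R^A$ is null if $m<A$.

\subsubsection{Two generic properties}
At every $\lambda\ne0$, the map $(h_0,P,E,B)$ is a submersion in the $1$-jet of $f$. Indeed, the values of the fields control $h_0$ and $P$. Since $f_1,\dots,f_k$ are independent, their first derivatives control $B$, and those of $f_0$ control $E$. Hence for generic $f$ the sets
$$\Sigma_\nu=\{\lambda\in\Lambda:h_0=\nu,\ (E,B)\in\mathcal S\},\qquad \nu=-1,0,1,$$
are empty or are manifolds of dimension
\begin{equation}\label{dimS}
2n-1-k-\tfrac12(k-1)(k-2)=D-\kappa.
\end{equation}

The next lemma is analogous to the corank one theorems of \cite{BK,CJT}.

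\begin{lemma}\label{corank}
For generic $f$ the following holds. Let $\lambda(t)$ be an extremal with $P\ne0$ and $\dot q\ne0$ on an interval. Let $\mu(t)$ solve \eqref{adj} with the same control and the same projection $q(t)$. If $P(\mu(t))$ is parallel to $u(t)$ on this interval, then $\mu$ is a multiple of $\lambda$.
\end{lemma}

\begin{proof}
Pairs of independent covectors $\lambda,\mu$ at the same point form a manifold of dimension $3n$. Fix $i\ne j$, and consider the open set where $h_i(\lambda)\ne0$ and $\dot q\ne0$. Move the pair by \eqref{adj} with $u=P(\lambda)/|P(\lambda)|$, and put
$$G(t)=h_i(\lambda(t))h_j(\mu(t))-h_j(\lambda(t))h_i(\mu(t)).$$
The derivative $G^{(m)}(0)$ is a smooth function of the initial pair and of the $m$-jet of $f$.

Take a function $\psi$ with $\psi(q(t))=t+O(t^2)$, and a field $X$ with $\la\lambda,X\ra=0$ and $\la\mu,X\ra=1$ at $t=0$. Vary the system by
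$$\delta f_i=-h_j(\lambda(0))\,\psi^mX,\qquad \delta f_j=h_i(\lambda(0))\,\psi^mX.$$
The direct effect on $P(\lambda(t))$ is $O(t^{m+1})$. The field $f_{u(t)}$ changes by $O(t)\psi^mX$. So the variations of $\lambda(t)$ and $\mu(t)$ are $O(t^{m+1})$, and
$$\delta G(t)=\big(h_i(\lambda(0))^2+h_j(\lambda(0))^2\big)t^m+O(t^{m+1}).$$
Thus $(G(0),\dots,G^{(3n)}(0))$ is a submersion in the jet variable. It has $3n+1$ components, so for generic $f$ it never vanishes.
\end{proof}

Let $\mathcal G$ be the generic set on which \eqref{dimS} and Lemma~\ref{corank} hold. The lemma has two consequences for $f\in\mathcal G$.

First, call an arc of an extremal with $P\ne0$ \emph{ample} if the variations $v\perp u$ of its control move the endpoint, to first order, in all directions of the hyperplane $\ker\lambda$. A covector annihilates these directions exactly when it satisfies $P(\mu)\parallel u$ along the arc. So every arc with $P\ne0$ and $\dot q\ne0$ is ample. Ampleness persists under small changes of the system and of the arc.

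Second, let an extremal over a time-optimal trajectory have an ordinary switching. Then it contains an arc with $P\ne0$, and $\dot q\neq0$ on part of this arc by injectivity. So it is a positive multiple of the extremal of Proposition~\ref{index}. By Proposition~\ref{limits}, \emph{all its ordinary switchings occur on $\Sigma_\nu$.}

\subsubsection{Near a switching}
\begin{lemma}\label{arcs}
Let $\bar p$ be an ordinary point. For $p\in\Lambda$ near $\bar p$ and small $t\ne0$, the position at time $t$ of an extremal with $\lambda(0)=p$ is uniquely determined, and is a $C^1$ function of $(t,p)$.
\end{lemma}

\begin{proof}
We use a blow-up, as in \cite{AB2,CFOR}. Let $t>0$; the other case follows by reversing time. Take coordinates on $T^*M$ that include $P$, and write $\lambda(t)=p+t\zeta$. Let $\zeta_P$ be the $P$-part of $\zeta$. In the time $s=\log t$ we get the system
$$p'=0,\qquad t'=t,\qquad \zeta'=-\zeta+\Big(\vec h_0+\sum u_i\vec h_i\Big)(p+t\zeta),\qquad u=\zeta_P/|\zeta_P|.$$
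It is smooth near its equilibria, which are given by $t=0$, $\zeta=\zeta_+(p)$, with $\zeta_P=d\,u_+$. The linearization in $\zeta$ is block triangular with blocks $-I+B\pi/d$ and $-I$, where $\pi$ is the orthogonal projection onto $u_+^\perp$. The matrix $B\pi$ has the same eigenvalues as the skew-symmetric matrix $\pi B\pi$. So both blocks are stable.

The local center-unstable manifold \cite{HPS} is therefore a $C^1$ graph $\zeta=g(t,p)$. It contains every orbit that stays near the equilibrium for all negative times. By Theorem~\ref{AB}, an extremal starting at $p$ satisfies $\zeta\to\zeta_+(p)$ as $s\to-\infty$. Hence $\lambda(t)=p+tg(t,p)$.
\end{proof}

When an extremal crosses a hypersurface $\Pi\subset M$ transversally, its \emph{trace} on $\Pi$ is the restriction of the covector to $T\Pi$. This is a point of $T^*\Pi$, a manifold of dimension $D$. The following perturbation lemma is of the kind used for generic geodesic flows \cite{KT}.

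\begin{lemma}\label{kick}
Let $\lambda(t)$, $t\in[a,b]$, be an extremal with $P\ne0$ and injective projection, crossing $\Pi$ transversally at time $b$. Let $V$ be a small ball around $q(s)$, where $a<s<b$ and $\dot q(s)\ne0$. Then there are fields $X_1,\dots,X_D$ supported in $V$ with the following property. If $f_0$ is replaced by $f_0+\sum\alpha_mX_m$, the trace on $\Pi$ of the extremal starting at $\lambda(a)$ has invertible differential in $\alpha$ at $\alpha=0$. The same holds backward in time.
\end{lemma}

\begin{proof}
Let $Y=(\delta\xi,\delta x)$ be a solution of the system $\dot\lambda=\vec H$ linearized along $\lambda=(\xi,x)$. Up to sign, the symplectic product of $Y(b)$ with the variation of $\lambda(b)$ caused by a field $X$ is
$$\int\big(\la\delta\xi,X\ra+\la\xi,DX\,\delta x\ra\big)dt.$$
Suppose that it is zero for all $X$ supported in $V$. Using fields that vanish on the curve, we get $\delta x=\gamma(t)\dot x$ near $s$. Integration by parts then gives $\delta\xi=\frac d{dt}(\gamma\xi)$. So $Y=\gamma\vec H+\dot\gamma e$, where $e=(\xi,0)$.

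Both $\vec H$ and $e$ solve the linearized system, because $H$ is homogeneous of degree one. Hence $\dot\gamma\vec H+\ddot\gamma e=0$, and projecting to $M$ we find $\dot\gamma=0$. Thus $Y$ is a constant multiple of $\vec H$, and the variations of $\lambda(b)$ span a space containing $\ker dH$. By transversality, the differential of the trace maps $\ker dH$ onto the tangent space of $T^*\Pi$.
\end{proof}

\subsubsection{Between two switchings}
Let $\Omega\subset M$ be open. Let $\mathcal A$ be the set of all $(f,q,q',\tau)$, with $f$ any tuple of fields, such that $f$ has a trajectory in $\Omega$ going from $q$ to $q'$ in time $\tau>0$. We call an arc in $\Omega$ \emph{extreme} if its data $(f,q,q',\tau)$ are not interior to $\mathcal A$, the weak topology being used for $f$. Time-optimal arcs are extreme, and the property passes to limits. It is not affected by changes of $f$ outside $\Omega$.

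\begin{lemma}\label{rect}
Fix $f$, $\Omega$, $\nu$ and hypersurfaces $\Pi,\Pi'$. Consider all extremals with $H=\nu$ that contain an ample arc, and whose projections are extreme arcs from $\Pi$ to $\Pi'$. The set $\mathcal R\subset T^*\Pi\times T^*\Pi'$ of pairs of their initial and final traces is $D$-rectifiable if $\nu\ne0$, and $(D+1)$-rectifiable if $\nu=0$.
\end{lemma}

\begin{proof}
Let $C$ be the set of $x=(q,q',\tau)\in\Pi\times\Pi'\times\R$ for which $(f,x)$ is not interior to $\mathcal A$. The ambient manifold has dimension $D+1$, and we work in its charts. Take one of the extremals, with data $x\in C$ and traces $z,z'$, and put $\xi=(-z,z',-\nu)$.

On the ample arc replace $u$ by
$$(1-\sigma)\frac{u+v_\theta}{\sqrt{1+|v_\theta|^2}},\qquad \theta\in\R^{n-1}.$$
Here $v_\theta\perp u$ depends linearly on $\theta$, and is chosen so that the $\theta$-derivatives of the endpoint span $\ker\lambda$. This control is admissible for small $\sigma\ge0$. Let the initial point vary as well, and let the duration vary by rescaling time. The first variation of the endpoint satisfies
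$$\la\lambda(\tau),\delta q'\ra=\la\lambda(0),\delta q\ra+\nu\,\delta\tau-c\,\delta\sigma,$$
where $c>0$ is the integral of $|P|$ over the ample arc.

So the endpoint is a local diffeomorphism in $(\theta,\sigma)$. Solving for these variables, we get a smooth function $\sigma(x')$, defined near $x$, with $\sigma(x)=0$ and $d_x\sigma=-\xi/c$. Points with $\sigma>0$ are attained by admissible controls. By the implicit function theorem, so are all nearby points for all nearby systems. Hence $\sigma\le0$ on $C$, and for some integer $L\ge|\xi|$ we have
\begin{equation}\label{prox}
\la\xi,x'-x\ra\ge-L|x'-x|^2\qquad\text{for }x'\in C,\ |x'-x|\le1/L.
\end{equation}

The rest is the classical argument for normals to a closed set, cf.\ \cite{Fe,Mi}. Fix $L$, and cut the set of pairs $(x,\xi)$ that satisfy \eqref{prox} and $|\xi|\le L$ into countably many pieces of small diameter. For two pairs in one piece, with difference $(\Delta x,\Delta\xi)$, adding the two inequalities gives
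$$\la\Delta\xi,\Delta x\ra\le2L|\Delta x|^2,\qquad\text{hence}\qquad |3L\Delta x-\Delta\xi|\ge L|\Delta x|.$$
So on each piece $(x,\xi)$ is a Lipschitz function of $3Lx-\xi\in\R^{D+1}$.

If $\nu\ne0$, write $x=(y,\tau)$ and $\xi=(\eta,-\nu)$. The two inequalities also give $|\nu||\Delta\tau|\le L|\Delta y|+L|\Delta x|^2$. On a small piece, therefore, $|\Delta\tau|\le L'|\Delta y|$. It follows that $\la\Delta\eta,\Delta y\ra=\la\Delta\xi,\Delta x\ra\le L''|\Delta y|^2$. The same argument now represents $(y,\eta)$ as a Lipschitz function of a point of $\R^D$.
\end{proof}

\subsubsection{Counting dimensions}
Put $\chi=1$ if $\nu=0$, and $\chi=0$ otherwise. The theorem amounts to the inequality $N\kappa\le D+(N-1)\chi$. So fix $\nu$ and $N\ge1$ with
\begin{equation}\label{toomany}
N\kappa>D+(N-1)\chi.
\end{equation}
For a rational $T>0$, call $(f,\lambda,t)$ a \emph{bad triple} if $f\in\mathcal G$, $\lambda$ is an extremal on $[0,T]$ with $H=\nu$ over a time-optimal trajectory, and $t=(t_1<\dots<t_N)$ are ordinary switchings of $\lambda$. Rational $T$ suffice, since we may shorten the trajectory.

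With the weak topology for $f$ and the uniform one for $\lambda$, bad triples form a separable metric space. It is therefore enough to prove the following: every bad triple $(\bar f,\bar\lambda,\bar t)$ has a neighbourhood in this space whose projection to $\F$ is nowhere dense.

For $j=1,\dots,N-1$ choose times $\bar t_j<s_j<s_j'<\bar t_{j+1}$ such that $P\ne0$ on $(\bar t_j,s_j]$ and on $[s_j',\bar t_{j+1})$, and the velocity is nonzero at $s_j$ and $s_j'$. Let $\Pi_j$ and $\Pi_j'$ be small discs, transversal to the trajectory at these two times. Choose balls $V_j$ and $V_j'$ as in Lemma~\ref{kick}, on the arcs $(\bar t_j,s_j)$ and $(s_j',\bar t_{j+1})$ respectively. The trajectory is injective, so we can arrange that:
\begin{itemize}
\item it meets each closed disc only once;
\item the closed balls are disjoint, and it meets each of them only during the corresponding open time interval.
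\end{itemize}
Let $\Omega$ be the complement of the closed balls. Lemma~\ref{kick} provides $D$ fields in each ball, forward in time for $V_j$ and backward for $V_j'$. Let $f^\alpha$ be the system obtained by adding to $f_0$ their linear combination with coefficients
$$\alpha\in\R^A,\qquad A=2(N-1)D.$$

Let $\mathcal K$ be the set of triples $(f,\lambda,t)$ in a small closed neighbourhood of $(\bar f,\bar\lambda,\bar t)$ such that $\lambda$ is an extremal of $f$ with $H=\nu$, all $\lambda(t_j)$ belong to $\Sigma_\nu$, and the arcs from $\Pi_j$ to $\Pi_j'$ are extreme. If the neighbourhood is small enough, every extremal in it with $\lambda(t_j)\in\Lambda$ has the following properties.
\begin{enumerate}
\item It crosses each disc once, transversally.
\item Its arc from $\Pi_j$ to $\Pi_j'$ lies in $\Omega$ and contains an ample arc.
\item It satisfies $P\ne0$ between $t_j$ and $\Pi_j$, and between $\Pi_j'$ and $t_{j+1}$. These two arcs meet no ball other than $V_j$ and $V_j'$, respectively.
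\item The differentials of Lemma~\ref{kick} are invertible along it.
\end{enumerate}
All of this follows by continuity, except the absence of further zeros of $P$ near $t_j$. For that, note that $0\notin E+BU$ at $\bar\lambda(\bar t_j)$. So a fixed linear functional is positive on $E+BU$ nearby, and its value on $P$ is strictly increasing.

The set $\mathcal K$ contains all bad triples near the given one. Its projection $\mathcal K_0\subset\F$ is closed. Indeed, if $f^{(m)}\to f$ weakly, a subsequence of the extremals converges uniformly and their controls converge weakly. Equation \eqref{adj}, the identity $\la P,u\ra=|P|$ and all the conditions defining $\mathcal K$ pass to the limit.

Suppose that $\mathcal K_0$ has an interior point. Then there is $f\in\mathcal G$ such that $f^\alpha\in\mathcal K_0$ for all small $\alpha$. For such an $\alpha$ take $(f^\alpha,\lambda,t)\in\mathcal K$. Put $p_j=\lambda(t_j)$, and let $z_j,z_j'$ be the traces on $\Pi_j,\Pi_j'$. Since $f^\alpha=f$ on $\Omega$, we have
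$$p_j\in\Sigma_\nu,\qquad (z_j,z_j')\in\mathcal R_j,$$
where $\Sigma_\nu$ and the sets $\mathcal R_j$ of Lemma~\ref{rect} are those of $f$. They do not depend on $\alpha$. In particular $\Sigma_\nu$ is not empty, so $D\ge\kappa$. For $N=1$ this already contradicts \eqref{toomany}.

Let $N\ge2$. By Lemma~\ref{arcs} and (3), near each pair $(p,\alpha)$ that occurs, the traces are $C^1$ functions
$$z_j=Z_j(p_j,\alpha),\qquad z_j'=Z_j'(p_{j+1},\alpha).$$
By (3) and (4), the differential of $(Z_j,Z_j')_j$ in $\alpha$ is block diagonal and invertible. So locally $\alpha$ is a $C^1$ function of
$$(p,z,z')\in\Sigma_\nu^N\times\mathcal R_1\times\dots\times\mathcal R_{N-1}.$$
Countably many such neighbourhoods cover the pairs $(p,\alpha)$ that occur. By \eqref{dimS} and Lemma~\ref{rect}, a neighbourhood of $0$ in $\R^A$ is then rectifiable of dimension
$$N(D-\kappa)+(N-1)(D+\chi)=A+D+(N-1)\chi-N\kappa.$$
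By \eqref{toomany} this is less than $A$, which is impossible. Hence $\mathcal K_0$ is nowhere dense. \qed

\subsection{Proof of Theorem \ref{spiral}}
In this subsection the constants in $O(\eps)$ depend only on $k$. The other constants may depend on the system, but not on $T$ or on the controls.

\subsubsection{The extremal}
Take $T$ so small that \eqref{third} holds with $2\eps$ along every solution of \eqref{adj} with $\lambda(0)=\bar\lambda$, for $|t|\le T$ and any admissible control. By the Jacobi identity,
$$h_{0ij}=h_{i0j}-h_{j0i}=2J_{ji}+O(\eps).$$
Put $x(t)=\int_0^tu$. Integrating the derivatives of $h_{0j}$ and $h_{ij}$, we get for every such solution
\begin{equation}\label{EB}
E=Sx+tO(\eps),\qquad B=2tJ+tO(\eps).
\end{equation}
In the variables $X=x/t$, $p=P/t^2$ and the time $s=\log|t|$, on both sides of $t=0$, this gives
\begin{equation}\label{blow}
X'=-X+u,\qquad p'=-2p+SX+2Ju+O(\eps).
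\end{equation}

Drop the error term and put $u=p/|p|$. The resulting system has the periodic orbit
$$p=e^{\mathrm is},\qquad X=\frac{e^{\mathrm is}}{1+\mathrm i}$$
in the first coordinate plane. We check that it is stable. Write $p=(\rho e^{\mathrm i\theta},p^\perp)$ and $SX=((a+\mathrm ib)e^{\mathrm i\theta},X^\perp)$. By rotational symmetry, $\theta$ does not enter the equations. Up to terms of second order in $p^\perp$ we have
$$\theta'=\frac{b+2}\rho,\qquad a'=-a+\theta'b+3,\qquad b'=-b-\theta'a+1,\qquad \rho'=a-2\rho.$$
The orbit becomes the equilibrium $(a,b,\rho)=(2,-1,1)$, $X^\perp=p^\perp=0$, at which $\theta'=1$. The linearized equations are
\begin{gather*}
\delta a'=-\delta a+\delta\rho,\qquad \delta\rho'=\delta a-2\delta\rho,\qquad \delta b'=-\delta a-3\delta b+2\delta\rho,\\
(X^\perp)'=-X^\perp+p^\perp,\qquad (p^\perp)'=X^\perp-2p^\perp.
\end{gather*}
Their eigenvalues are $-3$ and $(-3\pm\sqrt5)/2$, and all are negative. A quadratic Lyapunov function then shows that, for small $\eps$, a solution of \eqref{blow} with $u=p/|p|$ that starts $O(\eps)$-close to the orbit stays $O(\eps)$-close to it as $s$ increases.

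For small $\eta>0$, use the control $e^{\mathrm i\log|t|}$ for $|t|\le\eta$, and the feedback $u=P/|P|$ for $|t|>\eta$. By \eqref{EB}, the point $(X,p)$ is $O(\eps)$-close to the orbit at $|t|=\eta$. So the feedback is defined, and this closeness persists, up to $|t|=T$. Let $\eta\to0$ along a sequence for which the solutions converge uniformly. The limit is an extremal $\hat\lambda$ with $\hat\lambda(0)=\bar\lambda$, and for $t\ne0$ it satisfies
\begin{equation}\label{size}
|P|=t^2(1+O(\eps)),\qquad |p^\perp|=O(\eps),\qquad t\dot\theta=1+O(\eps).
\end{equation}
Its control $\hat u$ has the stated properties. From now on $P$ and $B$ refer to $\hat\lambda$, and $\hat q$ is its projection.

\subsubsection{Optimality}
Let $q(t)$, $-T\le t\le\tau$, be a trajectory with control $u$, where
$$\tau\le T,\qquad q(-T)=\hat q(-T),\qquad q(\tau)=\hat q(T).$$
We show that $\tau=T$ and $u=\hat u$. For small $T$ everything takes place in one chart. Put
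$$v=u-\hat u,\qquad y(t)=\int_{-T}^tv,\qquad m=\int_{-T}^\tau|y|,\qquad \hat f=f_0+f_{\hat u}.$$
Note that $|y|\le4T$ and $m^2\le2T\int|y|^2$.

We apply the Goh transformation \cite{Go} in the form $r(t)=e^{-f_{y(t)}}(q(t))$. By the variation formula for flows,
$$\dot r=\Big((e^{-f_y})_*(\hat f+f_v)-\int_0^1(e^{-sf_y})_*f_v\,ds\Big)(r)=\hat f(r)+R(t,r)+O(|y|^3),$$
where
$$R=[f_y,\hat f]+\tfrac12[f_y,f_v]+\tfrac12[f_y,[f_y,\hat f]]+\tfrac13[f_y,[f_y,f_v]].$$
The field $R$ and its first derivatives in $r$ are $O(|y|)$. Gronwall's inequality gives $|r-\hat q|\le Cm$.

Let $\varphi$ be a smooth function with $\varphi=0$ and $d\varphi=\bar\lambda$ at $\hat q(0)$. Put $\varphi_t=\varphi\circ\Phi_t^{-1}$, where $\Phi_t$ is the flow of $\hat f$ from time $0$. At the point $\hat q(t)$ we have $\varphi_t=0$ and $d\varphi_t=\hat\lambda(t)$. Therefore
$$\frac d{dt}\varphi_t(r(t))=\la\hat\lambda,R(t,\hat q)\ra+O(m|y|+|y|^3).$$
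By \eqref{adj}, \eqref{third} and \eqref{EB},
$$\la\hat\lambda,R(t,\hat q)\ra=-\la\dot P,y\ra+t\la Jy,v\ra-\tfrac12\la Sy,y\ra+O(\eps)\big(|y|^2+t^2|v|^2\big).$$
We integrate the first term by parts. Since $|u|\le1$ and $\hat u=P/|P|$, we have $\la P,v\ra\le-\frac12|P||v|^2$, and $|P|$ is given by \eqref{size}. The main terms combine into $-\frac12$ times the form
$$t^2|v|^2-2t\la Jy,v\ra+\la Sy,y\ra=|tv-Jy|^2+|Jy|^2+|y|^2\ge\tfrac12t^2|v|^2+|y|^2.$$
This form absorbs all the errors if first $\eps$ and then $T$ are small. We obtain
\begin{equation}\label{key}
\varphi_\tau(r(\tau))+\la P(\tau),y(\tau)\ra\le-\frac14\int_{-T}^\tau|y|^2dt.
\end{equation}

Put $\Delta=T-\tau$. We have $|q(\tau)-\hat q(\tau)|\le C\Delta$ and $|r(\tau)-\hat q(\tau)|\le Cm$. Since $q(\tau)=e^{f_{y(\tau)}}(r(\tau))$ and $f_1,\dots,f_k$ are independent, it follows that $|y(\tau)|\le C(\Delta+m)$. Hence the left-hand side of \eqref{key} equals $\varphi_\tau(q(\tau))+O(\Delta^2+m^2)$.

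On the other hand, $\la\bar\lambda,f_0+f_w\ra=1$ for every $w\in U$. So for small $T$ we have $\varphi_\tau(q(\tau))=\varphi_\tau(\hat q(T))\ge\Delta/2$. Altogether,
$$\frac\Delta2+\frac14\int|y|^2\le C(\Delta^2+m^2)\le2CT\Big(\Delta+\int|y|^2\Big).$$
For small $T$ this forces $\Delta=0$ and $y\equiv0$. \qed

\subsection{Proof of Theorem \ref{main}}
\subsubsection{The case $4n<(k+1)(k+2)$}
By parity, this inequality means that $2n\le k(k+3)/2$. The map $(P,E,B)$ has $k(k+3)/2$ components, and for generic $f$ it is transversal to $0$ on $T^*M$ minus the zero section. Its zero set there is invariant under dilations, so it is empty or has positive dimension. By the inequality, it is empty.

Take a time-optimal trajectory and its extremal of finite index. The control is continuous where $P\neq0$, and Proposition~\ref{limits} applies at every zero of $P$. So the control has one-sided limits everywhere, and they differ only at ordinary switchings. If there are at least $N\ge1$ of these, Theorem~\ref{count} gives
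$$N(\kappa-1)\le2n-3\le\kappa+2k-3.$$
The case $k=2$ does not occur, since $n>k$. For $k=3$ we have $n=4$ and $2N\le5$. For $k=4$ we have $5N\le11$. For $k\ge5$ we have $\kappa+2k-3<2(\kappa-1)$, so $N\le1$.

\subsubsection{The case $4n\ge(k+1)(k+2)$}
Take coordinates $(x_0,x,z)\in\R\times\R^k\times\R^\ell$, where $\ell=n-k-1$. On $\R^{k+1}$ consider the one-form
$$\omega^0=x_0(x_1dx_2-x_2dx_1)-\tfrac12\la Sx,x\ra\,dx_0.$$
Its differential is
$$d\omega^0=dx_0\wedge\la Sx,dx\ra+2x_0\,dx_1\wedge dx_2.$$
The values of $d\omega^0$ fill a subspace of dimension $k+1$ in the space of constant two-forms, which has dimension $k(k+1)/2$. Our hypothesis says precisely that
$$k+1+2\ell\ge k(k+1)/2.$$
So there are one-forms $\beta^1,\dots,\beta^\ell,\gamma^1,\dots,\gamma^\ell$ on $\R^{k+1}$, with linear coefficients, whose differentials together with this subspace span all constant two-forms. Put $\omega=\omega^0+\sum_m z_m\gamma^m$ and
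$$f_a=\partial_{x_a}+\omega_a\,\partial_{x_0}+\sum_m\beta^m_a\,\partial_{z_m},\qquad a=0,\dots,k,$$
where $\omega_a$ and $\beta^m_a$ are the coefficients of $dx_a$.

Let $\xi_a,\eta_m$ be the momenta dual to $x_a,z_m$, and let $\bar\lambda=dx_0$ at the origin. Up to terms of second order at $\bar\lambda$,
$$h_a=\xi_a,\qquad h_{ab}=(d\omega^0)_{ab}+\sum_mz_m(d\gamma^m)_{ab}+\sum_m\eta_m(d\beta^m)_{ab}.$$
Thus at $\bar\lambda$ we have $h_0=1$, $P=E=0$, $B=0$, and the map $(h_0,P,E,B)$ is a submersion there. Moreover $h_{cab}=\partial_{x_c}(d\omega^0)_{ab}$, so that $h_{00j}=h_{lij}=0$ and $h_{i0j}=S_{ji}$.

This germ extends to an element of $\F$. To see this, take any system, choose coordinates in which $f_i(0)=\partial_{x_i}$ for $i=1,\dots,k$, and glue with a cut-off function of small support.

By the submersion property, every system that is $C^2$-close to this one near the origin has a covector close to $\bar\lambda$ with $h_0=1$, $P=E=0$ and $B=0$. Conditions \eqref{third} hold at this covector by continuity. Theorem~\ref{spiral} gives the required trajectory. \qed

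\end{document}
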